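# The fastest possible dissipation of a smoothly stirred scalar

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast an incompressible flow with uniformly bounded spatial regularity can dissipate a passive scalar on $\mathbb T^d$, $d\ge2$. For Hölder, Lipschitz and $C^s$ flows, the extremal decay is $\exp(-e^{c\sqrt t})$. For uniformly smooth flows, the attainable rates are exactly $\exp(-e^{o(\sqrt t)})$. In particular, the classical double exponential lower bound is never attained in these classes. The extremal rates can be reached from every mean-zero initial datum. We also construct a single uniformly smooth flow that dissipates all mean-zero data superexponentially.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with $d\geq 2$, and consider
$$\partial_t\theta+u\cdot\nabla\theta=\Delta\theta,\qquad \nabla\cdot u=0,\qquad 0\ne\theta_0\in L^2_0. \tag{1}$$
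Here $L^2_0$ is the space of real mean-zero $L^2$ functions. Any fixed diffusivity reduces to (1) by rescaling $t$ and $u$. Write $\|\cdot\|$ for the $L^2$ norm with normalized measure, and $|u|_s=\sup_t\|u(t)\|_{C^s}$. Call $u$ *uniformly smooth* if $|u|_s<\infty$ for every $s$. We measure decay by
$$\mathcal L(t)=\log\log\frac{\|\theta_0\|}{\|\theta(t)\|}.$$

### Previous results

Poon [P] and Miles–Doering [MD] proved the double exponential lower bound $\mathcal L(t)\le C(1+t)$ for bounded flows. No better general bound was known, even for smooth flows; see [FI, Remark 2.23]. Exponential lower bounds are known for shear flows [HX, AX] and for certain random flows [HPRY, S].

Rowan [R] constructed the first superexponentially decaying solutions on the torus:

- double exponential decay for a bounded flow on $\mathbb T^2$;
- decay $e^{-ct^2}$ for a Lipschitz flow on $\mathbb T^3$;
- an unspecified superexponential rate for a uniformly smooth flow on $\mathbb T^4$.

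Each example concerns a particular datum. Kukavica–Xu [KX] obtained whole-space analogues for bounded drifts with a potential.

For Lipschitz flows, the extremal growth of $\mathcal L$ was thus known only to lie between $\log t$ and $t$. Rowan asked whether a uniformly smooth flow on $\mathbb T^2$ can produce double exponential decay, and whether one flow can dissipate all data superexponentially. We answer the first question negatively and the second positively, and we find the sharp rate.

### New results

**Theorem 1 (lower bound).** Let $u$ be divergence free with $U=\|u\|_{L^\infty}<\infty$. Every solution of (1) satisfies the following.

(a) If $u$ has a spatial modulus of continuity that is uniform in time, then $\mathcal L(t)=o(t)$.

(b) If $u\in L^\infty_tC^{0,\alpha}_x$ with $0<\alpha\le1$, then $\limsup_{t\to\infty}\mathcal L(t)/\sqrt t\le CU/\sqrt\alpha$, where $C$ is absolute.

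(c) If $u$ is uniformly smooth, then $\mathcal L(t)=o(\sqrt t)$.

**Theorem 2 (sharpness, for every datum).**

(a) For each $s\in\mathbb N$ there are $M,c,t_0>0$ such that every $\theta_0$ admits a divergence-free $u\in C^\infty$ with $|u|_s\le M$ and $\mathcal L(t)\ge c\sqrt t$ for $t\ge t_0$.

(b) For each nondecreasing $g(t)=o(\sqrt t)$ there are $t_0$ and $(M_r)_{r\ge0}$ such that every $\theta_0$ admits a divergence-free $u\in C^\infty$ with $|u|_r\le M_r$ for all $r$ and $\mathcal L(t)\ge g(t)$ for $t\ge t_0$.

**Theorem 3 (a universal flow).** There are a uniformly smooth divergence-free $u\in C^\infty([0,\infty)\times\mathbb T^d)$ and $t_0$ such that
$$\|\theta(t)\|\le\exp\Big(-\frac{t^{1+2/d}}{(\log t)^3}\Big)\|\theta_0\|\qquad\text{for all }\theta_0\in L^2_0,\ t\ge t_0 .$$

For this flow, the time average of $\|\nabla\theta\|^2/\|\theta\|^2$ tends to infinity uniformly in the datum. So no solution saturates at a Batchelor scale. As in [R], the uniform bounds on $u$ concern spatial derivatives only. We do not claim that the rate in Theorem 3 is optimal.

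A flow as in Theorem 3 cannot be small. Let $E_1$ be the first eigenspace of $-\Delta$, and let $p,q$ be the norms of the components of $\theta$ in $E_1$ and $E_1^\perp$. If $U\le\frac12$, then
$$\tfrac12(p^2-q^2)'\ge-p^2+2q^2-2Upq\ge-\tfrac32(p^2-q^2),$$
so data in $E_1$ decay at most exponentially.

### Method

At frequency $k$, equation (1) is approximately a scalar Cauchy–Riemann equation with a bounded potential. A gauge transformation, in the spirit of the Bers–Vekua similarity principle, flattens this potential. Hölder regularity lets us afford a gauge of size $k^c$. As a result, doubling the frequency takes time $\gtrsim\log k$.

To attain this speed, we stretch two waves of opposite frequency in the two halves of a shear flow. We cut off each wave where it is a factor $k^{-C}$ smaller than the other. Such gluing goes back to Meshkov [M]. Passing through pure Fourier modes, and using cheap moves to lower frequency, are ideas of Rowan [R].

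Theorem 3 follows by applying Theorem 2 to one direction at a time.

## 2. Proof of Theorem 1

We may assume $U>0$. In the next two statements, norms are taken over $(\tau,x)\in\mathbb R\times\mathbb T^d$.

**Lemma 2.1.** Let $\zeta\in\mathbb R^d$, $c\in\mathbb R$, $\varepsilon>0$, and let $b(\tau,x)$ be complex and measurable with $|b|\le U$. There is $w$ with $|w|\le C_0U^2/\varepsilon$, where $C_0$ is absolute, such that
$$\sqrt{\varepsilon/2}\,\|e^wf\|\le\|e^w(\partial_\tau-i\zeta\cdot\nabla+c-\varepsilon\tau+b)f\|$$
for all compactly supported $f\in H^1$.

*Proof.* For a kernel $K$ on $\mathbb R^2$, put
$$K*b(\tau,x)=\iint K(\sigma,y)\,b(\tau-\sigma,x-y\zeta)\,d\sigma\, dy .$$
The function $1/(2\pi(\sigma-iy))$ is a fundamental solution of $\partial_\sigma-i\partial_y$. Let $K_R$ be its product with a fixed smooth cutoff dilated to scale $R$. Then $\|K_R\|_{L^1}\le CR$ and $(\partial_\sigma-i\partial_y)K_R=\delta_0-\rho_R$, where $\rho_R=R^{-2}\rho(\cdot/R)$ and $\rho\in C_c^\infty$.

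Set $w=K_R*b$ and $b_R=\rho_R*b$. By mollification and dominated convergence, we may assume that $b$ is smooth. We have
$$|w|\le CUR,\qquad(\partial_\tau-i\zeta\cdot\nabla)w=b-b_R,\qquad|\partial_\tau b_R|+|\zeta\cdot\nabla b_R|\le CU/R .$$
Take $R=2CU/\varepsilon$. The function on the right of the claimed inequality is $(\mathcal S+\mathcal A)(e^wf)$, where
$$\mathcal S=-i\zeta\cdot\nabla+c-\varepsilon\tau+\operatorname{Re}b_R,\qquad \mathcal A=\partial_\tau+i\operatorname{Im}b_R .$$
The operator $\mathcal S$ is symmetric, $\mathcal A$ is antisymmetric, and
$$[\mathcal S,\mathcal A]=\varepsilon-\partial_\tau\operatorname{Re}b_R+\zeta\cdot\nabla\operatorname{Im}b_R\ge\varepsilon/2.$$
The lemma follows from $\|(\mathcal S+\mathcal A)h\|^2\ge\langle[\mathcal S,\mathcal A]h,h\rangle$. ∎

**Proposition 2.2.** Let $u(\tau,x)$ be as in case (a), (b) or (c) of Theorem 1. Choose $\varepsilon$ accordingly:

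- in case (a), any fixed $\varepsilon\in(0,1]$;
- in case (b), $\varepsilon=A/\log k$ with $A=8C_0U^2/\alpha$;
- in case (c), $\varepsilon=A/\log k$ with any fixed $A>0$.

Put
$$\mathcal H=\partial_\tau+\frac{-\Delta-k^2+u\cdot\nabla}{2k}-\varepsilon\tau .$$
Then $\|v\|\le k^C\|\mathcal Hv\|$ for all $k\ge k_0$ and all $v\in H^1_\tau L^2_x\cap L^2_\tau H^2_x$ supported in $|\tau|\le k^{1/4}$. The constants $C,k_0$ depend on $u$ only through its spatial bounds.

*Proof.* **Localization.** Let $r=k^{1/3}$ and $D=-i\nabla$. Take a real $\chi\in C_c^\infty(B_1)$ with $\int\chi^2=1$. For $\eta\in\mathbb R^d$ and a window $a(\tau,x,y)$, define
$$T_av(\tau,x,\eta)=r^{d/2}\int_{\mathbb R^d}a(\tau,x,ry)\,e^{i\eta\cdot y}\,v(\tau,x-y)\,dy .$$
Let $v_\eta=r^{-d/2}\chi((D-\eta)/r)v=T_{\check\chi}v$. Then $\int\|v_\eta\|^2d\eta=\|v\|^2$. Plancherel's theorem in $\eta$ gives
$$\|T_av\|_{L^2_{\tau,x,\eta}}\le C\,\big\|\sup_{\tau,x}|a|\big\|_{L^2_y}\|v\|. \tag{2}$$
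Define
$$\mathcal H_\eta=\partial_\tau+\frac\eta k\cdot(D-\eta)+\frac{|\eta|^2-k^2}{2k}-\varepsilon\tau+\frac{i\,u\cdot\eta}{2k}.$$
Using $u\cdot\nabla v=\nabla\cdot(uv)$, we compute
$$(\mathcal Hv)_\eta=\mathcal H_\eta v_\eta+\frac1{2k}\big(i\eta\cdot T_{a_1}v+rT_{a_2}v-r^2T_{\Delta\check\chi}v\big), \tag{3}$$
where
$$a_1=\check\chi(y)\big(u(\tau,x-y/r)-u(\tau,x)\big),\qquad a_2=\nabla\check\chi(y)\cdot u(\tau,x-y/r).$$

**Cases (a) and (b).** For $|\eta|\le2k$, Lemma 2.1 applies to $\mathcal H_\eta$ with $\zeta=\eta/k$ and $b=iu\cdot\eta/2k$. For $|\eta|>2k$, the supports of $v_\eta$ in time and frequency give $\operatorname{Re}\langle\mathcal H_\eta v_\eta,v_\eta\rangle\ge\frac12|\eta|\|v_\eta\|^2$. Hence, for all $\eta$,
$$\|v_\eta\|\le \frac{CB}{1+|\eta|/k}\|\mathcal H_\eta v_\eta\|,\qquad B=\varepsilon^{-1/2}e^{2C_0U^2/\varepsilon}.$$
Taking the $L^2$ norm in $\eta$ and using (2) and (3), we get
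$$\|v\|\le CB\|\mathcal Hv\|+CB\Big(k^{-1/3}+\big\|\sup_{\tau,x}|a_1|\big\|_{L^2_y}\Big)\|v\| .$$
In case (a), $B$ is fixed and the bracket tends to zero. In case (b), $B=\varepsilon^{-1/2}k^{\alpha/4}$ and the bracket is $O(k^{-\alpha/3})$. In both cases the last term can be absorbed.

**Case (c).** Here we keep the weight. Let $w_\eta=K_R*b$ as in Lemma 2.1, with the above $\zeta$ and $b$, so that $R=O(\log k)$. Put $m=\exp(\vartheta(\eta/k)\operatorname{Re}w_\eta)$, where $\vartheta\in C_c^\infty(B_3)$ equals $1$ on $B_2$. The formula and the equation for $w_\eta$ give
$$|\log m|\le C\log k,\qquad|\nabla_{\tau,x}\log m|+k|\nabla_\eta\log m|\le C\log^2k .$$
Write $\varrho=1+r|x-x'|+|\eta-\eta'|/r$. Use the second bound when $\varrho\le k^{1/4}$ and the first otherwise. This gives
$$m(\tau,x,\eta)\le C\varrho^{C}m(\tau,x',\eta').$$

If $a(\tau,x,\cdot)$ ranges over a bounded set of Schwartz functions, then for every $N$,
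$$|T_av(\tau,x,\eta)|\le C_N\iint_{\mathbb R^{2d}}\varrho^{-N}|v_{\eta'}(\tau,x')|\,dx'd\eta' .$$
This is the standard change-of-window estimate. To prove it, insert $v=\int(v_{\eta'})_{\eta'}d\eta'$. The resulting kernel has modulus
$$\Big|\int a(\tau,x,y)\,\check\chi(r(x-x')-y)\,e^{i(\eta-\eta')\cdot y/r}dy\Big|,$$
which is $O(\varrho^{-N})$ by integration by parts. Young's inequality now gives $\|mT_av\|\le C\|mT_{\check\chi}v\|$ in $L^2_{\tau,x,\eta}$. Since $u$ is uniformly smooth, this applies to the windows $ra_1$ and $a_2$.

For $|\eta|\le2k$, use Lemma 2.1. For $|\eta|>2k$, take the real part of $\langle\mathcal H_\eta v_\eta,m^2v_\eta\rangle$ and use $(D-\eta)v_\eta=-irT_{\nabla\check\chi}v$. In both ranges,
$$\|mv_\eta\|\le\frac{C\varepsilon^{-1/2}}{1+|\eta|/k}\|m\mathcal H_\eta v_\eta\|+\frac{Cr}k\|mT_{\nabla\check\chi}v\| .$$
By (3), in $L^2_{\tau,x,\eta}$ we therefore have
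$$\|mT_{\check\chi}v\|\le C\varepsilon^{-1/2}\big(\|mT_{\check\chi}\mathcal Hv\|+k^{-1/3}\|mT_{\check\chi}v\|\big).$$
Absorb the last term and use $k^{-C}\le m\le k^C$. ∎

*Proof of Theorem 1.* The function $F(t)=\log(\|\theta_0\|/\|\theta(t)\|)$ is continuous and nondecreasing, and it is finite by backward uniqueness. Define
$$\lambda(t)=e^{16\varepsilon(t+t_0)}\ \text{ in case (a)},\qquad\lambda(t)=e^{8\sqrt{A(t+t_0)}}\ \text{ in cases (b), (c)},$$
with $\varepsilon\le1/32$ in case (a). Take $t_0$ large, and in particular so that $\lambda(0)>F(2)$. Let $\Phi(t)=\int_0^t\lambda$.

For $T\ge3$, let $t_*$ minimize $F-\Phi$ on $[0,T]$. On $[0,1]$ we have $F-\Phi\ge-\Phi(1)>F(2)-\Phi(2)$, so $t_*>1$.

Suppose $t_*\le T-1$. Put $k^2=\lambda(t_*)$ and $\tau=2k(t-t_*)$. In every case $\lambda'(t_*)=16\varepsilon k^2$, and $\lambda'\ge8\varepsilon k^2$ for $|t-t_*|\le1$. On that interval, minimality gives
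$$F(t)-F(t_*)\ge\Phi(t)-\Phi(t_*)\ge k\tau/2+\varepsilon\tau^2 .$$
The function $v=e^{k\tau/2+\varepsilon\tau^2/2}\theta/\|\theta(t_*)\|$ solves $\mathcal Hv=0$. It has the regularity required in Proposition 2.2, by parabolic $L^2$ theory. It satisfies $\|v(\tau)\|\le e^{-\varepsilon\tau^2/2}$ for $|\tau|\le 2k$. Since $\|\theta\|$ is nonincreasing, it also satisfies $\|v(\tau)\|\ge e^{-1/2}$ on $[-1/k,0]$.

Multiply $v$ by a time cutoff that equals $1$ for $|\tau|\le k^{1/4}/2$ and vanishes for $|\tau|\ge k^{1/4}$. Proposition 2.2 gives
$$(ek)^{-1/2}\le Ck^Ce^{-\varepsilon\sqrt k/8}.$$
This is false when $t_0$ is large, independently of $T$.

Hence $t_*>T-1$, and $F(T-1)\le F(t_*)\le\Phi(t_*)\le\Phi(T)$. Therefore
$$\mathcal L(t)\le\log\lambda(t+1)+\log(t+1)\qquad(t\ge2).$$
This proves (b). Since $\varepsilon$ in (a) and $A$ in (c) are arbitrarily small, it proves (a) and (c) as well. ∎

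## 3. Two control lemmas

A *control of duration $T$* is a smooth divergence-free field on $\mathbb R\times\mathbb T^d$ supported in $0\le t\le T$. Controls can be concatenated. A *$\xi$-wave* is a positive multiple of $\cos(\xi\cdot x+\alpha)$ for some $\alpha$. We write $P_K$ for the projection onto frequencies of length at most $K$.

Solution operators of (1) are $L^2$ contractions. So if $\tilde\theta$ solves (1) with an additive residual $\mathcal R$, then
$$\|\theta(T)-\tilde\theta(T)\|\le\|\theta(0)-\tilde\theta(0)\|+\int_0^T\|\mathcal R\|\,dt. \tag{4}$$
A field that is piecewise smooth in time can be made into a control by a time cutoff. This increases no norm $|u|_r$ and changes the final state arbitrarily little in $L^2$. We do this without comment whenever only an approximate final state is needed.

The first lemma turns approximate steering into exact steering. It alternates control of low frequencies with dissipation of high ones, as in Lebeau–Robbiano [LR]; compare the Newton scheme in [R]. Modes parallel to $\xi$ cannot be controlled at first order, so we reach them at second order.

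**Lemma 3.1 (exact landing).** For each $s$ there are $p,K_0$ with the following property. Let $f=\cos(\xi\cdot x+\alpha)$ with $\xi\in\mathbb Z^d\setminus\{0\}$, and let $K\ge\max(K_0,|\xi|^2)$ be an integer. If $\theta_0\in L^2_0$ and $\|\theta_0-f\|\le K^{-p}$, then a control of duration at most $4/K$ steers $\theta_0$ to a positive multiple of $f$. The control satisfies $|u|_s\le1$, and $|u|_r\le C(r,s,K)$ for all $r$.

*Proof.* Translate so that $\alpha=0$. Suppose $\theta_0=f+e$ with $\|e\|\le\epsilon\le K^{-p}$. Split $P_Ke=F_\parallel+F_\perp$, where $F_\parallel$ collects the frequencies in $\mathbb R\xi$. Write $\equiv$ for equality after applying $P_K$. The trigonometric polynomial
$$Q=\frac{1-\cos(4K\xi\cdot x)}{\sin(\xi\cdot x)}$$
satisfies $GQ\sin(\xi\cdot x)\equiv G$ whenever $G=P_KG$.

**Cancelling $F_\perp$.** Let $\pi_\eta$ be the projection onto $\eta^\perp$. If $\eta\in\mathbb Z^d\setminus\mathbb R\xi$, then $|\pi_\eta\xi|\ge1/|\eta|$. Since $QF_\perp$ has no frequencies in $\mathbb R\xi$, the formula
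$$\widehat{w_2}(\eta)=-\widehat{QF_\perp}(\eta)\,\frac{\pi_\eta\xi}{|\pi_\eta\xi|^2}$$
defines a real divergence-free field. It satisfies $-w_2\cdot\nabla f\equiv-F_\perp$.

**Cancelling $F_\parallel$.** Let a prime denote the derivative in direction $\xi/|\xi|$. Let $G$ have mean zero, frequencies in $\mathbb R\xi$, and $G'=F_\parallel$. Take a constant $h=K^C\epsilon\ge2\|QG\|_\infty$, and set $A=2(h+QG/|\xi|)^{1/2}$. Choose $\nu\in\mathbb Z^d$ orthogonal to $\xi$ with $K<|\nu|\le2K$. Define the divergence-free field
$$w_1=A\cos(\nu\cdot x)\frac\xi{|\xi|}-A'\sin(\nu\cdot x)\frac\nu{|\nu|^2}.$$
Then $w_1\cdot\nabla f=Af'\cos(\nu\cdot x)\equiv0$, and
$$\tfrac12(w_1\cdot\nabla)^2f\equiv\tfrac14(A^2f')'\equiv-h|\xi|^2f-F_\parallel .$$
Also $\|w_1\|_{C^r}\le K^{C_r}\epsilon^{1/2}$ and $\|w_2\|_{C^r}\le K^{C_r}\epsilon$.

**One step.** Apply $u=\tau^{-1}\beta(t/\tau)(w_1+w_2)$, where $\beta\in C_c^\infty(0,1)$ is nonnegative with integral one. Expand the evolution of $f$ to second order by Duhamel's formula.

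- The remainder, and the quadratic terms involving $w_2$, are $O(K^C\epsilon^{3/2})$ in $L^2$.
- The term linear in $w_1$ is annihilated exactly by $P_K$.
- In the two terms of order $\epsilon$, replacing the heat operators by the identity costs $O(K^C\tau\epsilon)$.

Under the same flow, $P_Ke$ changes by at most $\epsilon\int_0^\tau(K^2+K\|u(t)\|_\infty)\,dt$. Therefore
$$P_K\theta(\tau)=(e^{-|\xi|^2\tau}-h|\xi|^2)f+O\big(K^C(\tau\epsilon+\epsilon^{3/2})\big).$$
Now run the heat equation for time $1/K$. Take $\tau=K^{-q}$, choosing first $q$ and then $p$ large. The state is then a positive multiple of $f+e_1$, with
$$\|e_1\|\le\frac{\epsilon}{2K}+Ce^{-K}.$$

**Iteration.** Repeat the step with $K_j=2^jK$, $\epsilon_0=K^{-p}$ and $\epsilon_{j+1}=\epsilon_j/K_j$. For $K_0$ large, we have $\epsilon_j\le K_j^{-p}$ and $2Ce^{-K_j}\le K_j^{-p-j-1}\le\epsilon_{j+1}$. So the induction closes.

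The total time is at most $\sum2/K_j=4/K$. The normalizing factors are positive and equal to $1-O(2^{-j})$, so their product is positive. The $j$-th control has space-time $C^r$ norm at most $K_j^{C_r}\epsilon_j^{1/2}$, with $C_r$ independent of $p$. This tends to zero for every $r$, because $\epsilon_j\le2^{-j(j-1)/2}$. For $r=s$ it is at most $1$ once $p$ is large. The concatenation is the required control. ∎

**Lemma 3.2 (seeding a mode).** Let $\eta,\eta'\in\mathbb Z^d$ be linearly independent with lengths at most $K$, where $K\ge2$, and let $0<\sigma\le1$. Suppose $\|\theta_0\|\le1$ and $|\hat\theta_0(\eta)|\ge K^{-d}$. Then there is a control of duration at most $1/K$ after which $|\hat\theta(\eta')|\ge\sigma K^{-C}$. It has frequencies $\pm(\eta'-\eta)$ only, and $|u|_r\le C_r\sigma K^r$.

*Proof.* Let $m=\eta'-\eta$ and $q=\pi_m\eta'/|\pi_m\eta'|$, so that $q\cdot\eta'\ge1/(2K)$. For $u=\sigma q\cos(m\cdot x+\alpha)$,
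$$\frac d{dt}\big(e^{|\eta'|^2t}\hat\theta(\eta')\big)=-\frac{i\sigma\, q\cdot\eta'}2Z,\qquad Z=e^{|\eta'|^2t}\big(e^{i\alpha}\hat\theta(\eta)+e^{-i\alpha}\hat\theta(2\eta'-\eta)\big).$$
Choose $\alpha$ so that $|Z(0)|\ge K^{-d}$. The equation gives $|Z'|\le CK^2$ for $t\le K^{-2}$. So $e^{|\eta'|^2t}\hat\theta(\eta')$ changes by at least $\sigma K^{-C}$ between $t=0$ and $t=cK^{-d-2}$. After increasing $C$, the conclusion holds at one of these two times. ∎

## 4. Raising the frequency

In this section we work on $\mathbb T^2$, with coordinates $(x,y)$.

**Proposition 4.1.** Fix $s$. For every sufficiently small $\delta>0$, every sufficiently large integer $k$, and $n=\lfloor\delta k/\log k\rfloor$, any $(n,k)$-wave can be steered to a $(2n,k)$-wave. The control has duration at most $1/(3\log k)$ and satisfies $|u|_s\le1$.

By translation and scaling, we start from $\cos(nx+ky)$. For real $V(t,x)$, the function $\operatorname{Re}(e^{iky-k^2t}\varphi(t,x))$ solves (1) with $u=(0,V/k)$ provided that
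$$\varphi_t=\varphi_{xx}-iV\varphi. \tag{5}$$
The estimate (4) holds for (5) as well.

We will choose a large constant $B=B(s)$, then $\delta$, then $k$. Put
$$L=B\log k,\qquad\omega=e^{-L}=k^{-B}.$$
Write $X\preceq Y$ if $X\le k^CY$ for all large $k$, **with $C$ independent of $B$**. Write $f=O_*(Y)$ if $f$ and each of its derivatives are $\preceq Y$ in supremum norm, where $C$ may depend on the order. Only finitely many orders will be used.

### 4.1. Replacing a profile by one of lower frequency

**Lemma 4.2.** Let $\epsilon\in\{\omega,\omega^{12}\}$, $\tau=\epsilon^6$ and $1\le M\preceq1$. Let $\varphi$ be a nowhere vanishing solution of (5) on $[0,\tau]$, with $V=O_*(1)$ and $\varphi_x/\varphi=O_*(1)$. Assume that at time $\tau$:

1. $\epsilon^{23}\preceq|\varphi|\preceq1$;
2. $\|P_M\varphi\|\preceq\epsilon^{36}$;
3. a continuous argument of $\varphi$ has oscillation at least $\pi$ on every interval of length $1/M$.

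Let $\Psi=P_{M/6}\Psi$ with $\|\Psi\|\preceq1$. Then there is a real $\tilde V$ with $|\tilde V-V|_s\preceq\epsilon$ and the following property. Applying $\tilde V$ on $[0,\tau]$, and then the zero potential for time $T=36M^{-2}\log(1/\epsilon)$, takes $\varphi(0)$ to $\epsilon^{31}(\Psi+O_*(\epsilon^5))$.

*Proof.* Let $\Pi_tf=i\varphi\operatorname{Im}(f/\varphi)$. This is the pointwise real-orthogonal projection onto $i\varphi(t,x)\mathbb R$. We claim that
$$\|f\|\preceq\|\Pi_\tau f\|\qquad\text{whenever } f=P_Mf. \tag{6}$$
Let $|f|$ be maximal at $x_0$. Bernstein's inequality gives $|f(x)-f(x_0)|\le\frac12\|f\|_\infty$ for $|x-x_0|\le1/(2M)$. By hypothesis 3, this interval contains a point $x_1$ with $f(x_0)\in i\varphi(\tau,x_1)\mathbb R$. Thus $|\Pi_\tau f(x_1)|\ge\frac12\|f\|_\infty$. The Lipschitz constant of $\Pi_\tau f$ is $\preceq\|f\|_\infty$, so (6) follows.

On the range of $P_M$ we have $\operatorname{Re}\langle P_M\Pi_\tau f,f\rangle=\|\Pi_\tau f\|^2$. Hence $P_M\Pi_\tau$ is invertible there, with inverse of norm $\preceq1$. Since $e^{TM^2/36}=\epsilon^{-1}$, we can solve
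$$P_M\Pi_\tau f=\epsilon^{31}e^{-T\partial_x^2}\Psi\qquad\text{with } f=O_*(\epsilon^{30}).$$

By (5), $\varphi_t/\varphi=O_*(1)$, so hypothesis 1 holds throughout $[0,\tau]$ when $B$ is large. Therefore
$$\beta:=\operatorname{Im}(f/\varphi)=O_*(\epsilon^7),\qquad z:=i\beta\varphi=\tfrac12(f-\bar f\varphi/\bar\varphi)=O_*(\epsilon^{30}).$$
Set $\tilde V=V-\beta/\tau$. The function $\varphi+(t/\tau)z$ solves (5) with potential $\tilde V$, up to the residual
$$\frac t\tau(z_t-z_{xx}+iVz)-\frac{it}{\tau^2}\beta z .$$
The time integral of the norm of this residual is $\preceq\epsilon^{36}$.

By (4) and hypothesis 2, the true solution at time $\tau$ has $P_M$-part $\epsilon^{31}e^{-T\partial_x^2}\Psi$, up to an error of norm $\preceq\epsilon^{36}$. Its remaining part has norm $\preceq1$. After heat flow for time $T$, both this error and the remaining part are $O_*(\epsilon^{36})$, because $e^{-M^2T}=\epsilon^{36}$. ∎

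### 4.2. An approximate solution with growing frequency

Let $\mu'=4L\mu^2$ with $\mu(0)=1$. Stop at the time $t_1<1/(4L)$ at which $\mu=20000$. Put
$$R=\frac n{100L},\qquad N(t)=2LR\mu(t).$$
Thus $N$ increases from $n/50$ to $400n$.

Fix a smooth nondecreasing function $\gamma$ such that $\gamma(z)=z$ for $z\le1$, $\gamma\le1.05$ everywhere, and $\gamma$ is constant for $z\ge1.5$. On $[-1,\pi+1]$, define
$$Y=10+\gamma(\mu x)/\mu\quad(x\le\pi/2),\qquad Y(\pi-x)=Y(x),$$
$$a=\tfrac12\log\mu+L\mu(Y^2-R^2).$$
Direct calculation gives $a_{xx}+a_x^2-a_t=N^2+L^2q$, where
$$q=\mu^2\big((Y^2)_x\big)^2-4\mu^2\partial_\mu(\mu Y^2)+L^{-1}\mu\big((Y^2)_{xx}-2\big).$$
The function $q$ is bounded with all its $(x,\mu)$-derivatives. It vanishes in the two *end zones* $x\le1/\mu$ and $x\ge\pi-1/\mu$. Define
$$b=\int_0^x\sqrt{N^2+L^2q}\,dx',\qquad G=e^{a+ib},\qquad V_0=b_{xx}+2a_xb_x-b_t .$$
Taking real and imaginary parts shows that $G_t=G_{xx}-iV_0G$ exactly.

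The functions $b/(LR)$ and $a_x/L$ are bounded with all their $(x,\mu)$-derivatives, and $\partial_t=4L\mu^2\partial_\mu$. Hence $|V_0|_s\le C_sL^2R$. In the end zones $b_x=N$ and $a_{xx}=2L\mu$, so
$$\partial_xV_0=4L\mu N-N'=0 .$$
Consequently, the even $2\pi$-periodic extension $V$ of $V_0|_{[0,\pi]}$ is smooth and agrees with $V_0$ on $[-1/\mu,\pi+1/\mu]$. It satisfies $V=O_*(1)$ and
$$|V|_s\le C_sLn\le C_sB\delta k. \tag{7}$$

Let $\chi_0:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-0.9,\infty)$. Put $\chi=\chi_0(\mu x)\chi_0(\mu(\pi-x))$, and define the even periodic function
$$\psi(t,x)=\sum_{j\in\mathbb Z}\big[(\chi G)(t,2\pi j+x)+(\chi G)(t,2\pi j-x)\big].$$
We record four properties of $\psi$.

**It does not vanish.** On $[0,\pi]$, with $\ell=\min(x,\pi-x)$,
$$\psi=G(1+\rho),\qquad\rho=\chi_0(-\mu\ell)\,e^{-40L\mu\ell\mp2iN\ell}.$$
The sign is $-$ near $0$ and $+$ near $\pi$. If $2N\ell\le\pi/2$, then $\operatorname{Re}\rho\ge0$. Otherwise $|\rho|\le e^{-5\pi/R}\le1-1/k$. Therefore
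$$\operatorname{Re}(1+\rho)\ge1/k,\qquad\psi_x/\psi=O_*(1). \tag{8}$$

**Its size.** Let $G_{\max}(t)=\max_{[0,\pi]}|G|$. On $[0,\pi]$ we have $a(x)-a(0)=L(20\gamma+\gamma^2/\mu)\in[0,23L]$, where $\gamma=\gamma(\mu x)$. Hence
$$\omega^{23}/k\le|\psi|/G_{\max}\le2. \tag{9}$$

**Its residual.** Only derivatives of $\chi$ contribute to the residual. They are supported where $0.9\le\mu\ell\le1$. There the wave being cut off is at most $e^{-36L}$ times the other wave. Thus
$$\psi_t-\psi_{xx}+iV\psi=E\psi,\qquad E=O_*(\omega^{36}). \tag{10}$$

**Its spectrum.** We have $\chi G/G_{\max}=e^{iNx}H$, where $H$ is compactly supported and $|\partial_x^jH|\le C_jL^j$. Since $N\ge\sqrt k$, repeated integration by parts in the Fourier coefficients gives, at each fixed time,
$$P_{N/2}\psi/G_{\max}=O_*(\omega^{60}),\qquad(1-P_{2N})\psi/G_{\max}=O_*(\omega^{60}). \tag{11}$$

### 4.3. Making the solution exact

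An uncorrected error could grow at the exponential rate $N^2$ relative to $\psi$. We avoid this by prescribing the phase and solving for the modulus, which obeys a maximum principle.

**Lemma 4.3.** Suppose $\varphi(0)=\psi(0)(1+e)$ with $e(x)=O_*(\omega^{36})$. There is a real $V_1=O_*(\omega^{36})$ such that the solution of (5) with potential $V+V_1$ is $\psi\,(1+O_*(\omega^{36}))$ on $[0,t_1]$.

*Proof.* The function $\tilde\psi=\psi(1+e)$ satisfies $Z:=\tilde\psi_x/\tilde\psi=O_*(1)$. It also satisfies (10) with a new $E=O_*(\omega^{36})$. Let $h$ solve the real equation
$$h_t=h_{xx}+2(\operatorname{Re}Z)h_x-(\operatorname{Re}E)h,\qquad h(0)=1 .$$
By the maximum principle, $z=h-1$ satisfies $|z|\preceq\omega^{36}$. For each $j$,
$$\frac d{dt}\|\partial_x^jz\|^2+2\|\partial_x^{j+1}z\|^2\preceq(\|z\|_{H^{j+1}}+\omega^{36})\|\partial_x^jz\| .$$
Interpolating between $\|z\|$ and $\|\partial_x^{j+1}z\|$ and using Young's inequality gives $\frac d{dt}\|\partial_x^jz\|^2\preceq\omega^{72}$. Sobolev embedding and the equation then give $h=1+O_*(\omega^{36})$.

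Substitution shows that $h\tilde\psi$ solves (5) with potential $V+V_1$, where
$$V_1=2(\operatorname{Im}Z)\,h_x/h-\operatorname{Im}E .\qquad∎$$

### 4.4. Proof of Proposition 4.1

First apply Lemma 4.2 to $\varphi=e^{inx-n^2t}$ with zero potential, taking
$$\epsilon=\omega^{12},\qquad M=n/4,\qquad\Psi=P_{n/25}\psi(0)/G_{\max}(0).$$
By (11), we reach a positive multiple of $\psi(0)/G_{\max}(0)+O_*(\omega^{60})$. By (8) and (9), this is a positive multiple of $\psi(0)(1+O_*(\omega^{37}))$.

Next follow the solution of Lemma 4.3, divided by $G_{\max}(t_1)$. On the final interval $[t_1-\omega^6,t_1]$, modify it by Lemma 4.2 with
$$\epsilon=\omega,\qquad M=12n,\qquad\Psi=e^{2inx}.$$
Hypotheses 1 and 2 follow from (9) and (11), since $N(t_1)=400n$. For hypothesis 3, note that an interval of length $1/M$ contains one of length $1/(2M)$ that lies, modulo $2\pi$, in $[0,\pi]$ or $[-\pi,0]$. On $[0,\pi]$ we have $b_x\ge200n$ and $|\arg(1+\rho)|\le\pi/2$, and $\psi$ is even. So the argument has oscillation at least $200/24-\pi-o(1)>\pi$.

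Up to a positive factor, the solution of (1) is now within $k^C\omega^5$ of $\cos(2nx+ky)$. For $B$ large, Lemma 3.1 with $K=2k^2$ steers it exactly to a $(2n,k)$-wave.

Every potential used is within $k^C\omega\le1$ of $0$ or of $V$ in $C^s$. By (7), $|u|_s\le1$ if $\delta\le1/(2C_sB)$. The total time is $t_1+o(1/\log k)\le1/(3\log k)$. ∎

### 4.5. Iteration

**Proposition 4.4.** (a) For each $s$, there are a wave $f_*$ and a divergence-free $u_*\in C^\infty$ with $|u_*|_s\le1$ whose solution satisfies $\mathcal L(t)\ge c\sqrt t$ for large $t$, with $c>0$.

(b) For each $g=o(\sqrt t)$, there are a wave $f_*$ and a uniformly smooth divergence-free $u_*\in C^\infty$ whose solution satisfies $\mathcal L(t)\ge g(t)$ for large $t$.

*Proof.* Choose $\delta_1\ge\delta_2\ge\cdots$ with $\delta_s$ admissible in Proposition 4.1, and let $n_s(k)=\lfloor\delta_sk/\log k\rfloor$.

A *cycle of index $s$* starts from an $(n,k)$-wave with $n=n_s(k)$ and $k$ large. It first steers this to a $\xi$-wave, where $\xi=(2n,k)$. Set
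$$k'=k+\lfloor n^2/k\rfloor,\qquad n'\in\{n_s(k'),n_{s+1}(k')\},\qquad\xi'=-(n',k').$$
For large $k$, the vectors $\xi,\xi'$ are independent, $\xi\cdot\xi'<0$, and $|\xi|^2-|\xi'|^2\ge n^2/2$.

We now make Rowan's downhill move. Seed the mode $\xi'$ by Lemma 3.2, with $K=2k$ and $\sigma=k^{-s-1}$. The spectrum stays in $\{\pm((1-j)\xi+j\xi'):j\in\mathbb Z\}$. Because $\xi\cdot\xi'<0$, all these points except $\pm\xi'$ have length at least $|\xi|$. So heat flow for time $C_s(\log k)/n^2$ brings the normalized state within $(2k^2)^{-p}$ of some $\cos(\xi'\cdot x+\alpha)$. Lemma 3.1 then lands on an $(n',k')$-wave.

So far the cycle has taken time at most $1/(2\log k)$. We add heat flow so that it lasts exactly $1/\log k$. The cycle then has $|u|_s\le1$ and multiplies the norm by at most $e^{-k^2/(2\log k)}\le e^{-k}$. Moreover,
$$(\log k')^2-(\log k)^2\ge\frac{\delta_s^2}{\log k}.$$

Concatenate cycles, and let the $j$-th start at time $t_j$ with parameter $k_j$. Since $k_{j+1}\le2k_j$, we have $t_j\to\infty$. As long as only indices at most $s$ have been used, the last display gives $\log k_j\ge\delta_s\sqrt{t_j}$. Each cycle lasts less than one unit of time, so
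$$\mathcal L(t)\ge\delta_s\sqrt{t-2}\qquad(t\ge2).$$

Keeping $s$ fixed proves (a). For (b), pass from index $s$ to $s+1$ once two conditions hold: $k$ is large enough for index $s+1$, and $g(t)\le\delta_{s+1}\sqrt{t-2}$ at all later times. For each $r$, only finitely many cycles have index below $r$, and each of them is smooth. Hence $|u_*|_r<\infty$. ∎

These solutions extend to $\mathbb T^d$ by being constant in the remaining variables.

## 5. Arbitrary data and the universal flow

**Lemma 5.1.** Fix a wave $f_*$ of nonzero frequency. There are $\rho,T_0>0$ and $(M_r)$ such that every $\theta_0\in L^2_0$ within distance $\rho$ of the unit sphere of $E_1$ can be steered to a positive multiple of $f_*$. The control has duration at most $T_0$ and satisfies $|u|_r\le M_r$ for all $r$.

*Proof.* Write $f\to g$ if $g$ is an $L^2$ limit of positive multiples of states reachable from $f$. This relation is transitive, because solution operators are linear and continuous.

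*Claim: $f\to g$ whenever $f$ and $g$ are bounded and equimeasurable.* This rests on the classical approximation of rearrangements by incompressible flows (see [BG]), which we recall.

Replace $f$ and $g$ by their averages on a fine cubical grid. Decreasing rearrangement is an $L^2$ contraction, so some permutation of the cubes takes the first step function close to the second. This permutation is a product of exchanges of adjacent cubes.

To approximate one exchange, take a coordinate plane containing the long side of the box formed by the two cubes, with origin at the centre of the box. Let $H$ be the square of a smooth norm whose unit ball nearly fills the rectangular cross-section. The field $\nabla^\perp H$ is odd and homogeneous of degree one. So all its orbits have the same period, and its half-period map is $z\mapsto-z$. Multiply it by a cutoff depending only on $H$ and the other $d-2$ coordinates. This gives a smooth divergence-free field that exchanges the two cubes up to a set of arbitrarily small measure.

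Finally, running these flows fast enough makes diffusion negligible, by (4) applied to smooth approximations of the data. This proves the claim.

Now let $f\in E_1$ be a unit vector. Let $f^\sharp(x_1)$ be its rearrangement that is even in $x_1$ and nonincreasing on $[0,\pi]$. Since $f^\sharp$ is nonconstant, its projection onto $E_1$ is a positive multiple of $\cos x_1$. Heat flow therefore gives $f^\sharp\to\cos x_1$. Also, $\cos x_1$ is equimeasurable with $f_*$, normalized to have amplitude one. Thus
$$f\to f^\sharp\to\cos x_1\to f_* .$$

So some control takes $f$, after scaling, into the interior of the neighbourhood of $f_*$ given by Lemma 3.1 with $s=1$ and a fixed $K$. The same control works for all data near $f$. The unit sphere of $E_1$ is compact, so finitely many such controls suffice. Lemma 3.1 completes the steering with uniform bounds. ∎

**Lemma 5.2.** Fix $f_*$ as above. There are $C_1$ and $(M_r)$ such that the following holds for all large $X$. For every $\theta_0\in L^2_0$, there is a control of duration at most $C_1(\log X)^2$, with $|u|_r\le M_r$ for all $r$, after which either $\|\theta\|\le e^{-X}\|\theta_0\|$ or $\theta$ is a multiple of $f_*$.

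*Proof.* Consider heat flow for unit time. If it does not give the first alternative, then $\|\nabla\theta\|^2\le X\|\theta\|^2$ at some time in $(0,1]$. Stop at that time and normalize so that $\|\theta\|=1$.

At least three quarters of the energy lies in $0<|\eta|\le2\sqrt X$. So $|\hat\theta(\eta)|\ge X^{-d}$ for one such $\eta$. Choose a coordinate unit vector $\eta'$ independent of $\eta$. Apply Lemma 3.2 with $K=X$ and $\sigma=e^{-(\log X)^2}$. For each $r$, the resulting bound $C_r\sigma X^r$ is uniform in $X$.

The $E_1$-component now has norm at least $\sigma X^{-C}$. All other eigenvalues of $-\Delta$ on $L_0^2$ are at least $2$. So after heat flow for time $C(\log X)^2$, Lemma 5.1 applies to the normalized state. ∎

*Proof of Theorem 2.* In case (a), let $\Gamma(t)=c\sqrt t$. In case (b), let $\Gamma(t)=\max(g(16t),t^{1/4})$. Proposition 4.4 supplies $f_*$ and $u_*$ with $\mathcal L(t)\ge\Gamma(t)$ for large $t$. Let $C_1$ be the constant of Lemma 5.2 for this $f_*$. After decreasing $c$ in case (a), we have $C_1\Gamma(T/4)^2\le T/2$ for all large $T$.

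Consider a time window of large length $T$, and any state at its start. Apply Lemma 5.2 with $\log X=\Gamma(T/4)$. If the state becomes a multiple of $f_*$, run $u_*$ for time $T/4$ and then switch it off smoothly. In either case, the window multiplies the norm by at most $\exp(-e^{\Gamma(T/4)})$. The bounds on the control do not depend on $T$ or on the state.

Do this on each window $[2^j,2^{j+1}]$ with $j\ge j_0$, and take $u=0$ before. If $2^{j+1}\le t\le2^{j+2}$, then
$$\mathcal L(t)\ge\Gamma(2^{j-2})\ge\Gamma(t/16).$$
This proves both parts. ∎

*Proof of Theorem 3.* Apply Theorem 2(b) with $g(t)=t^{2/5}$. For large $t$, put $T=(3\log t)^{5/2}+1$. Then for any given vector in $L^2_0$, some control of duration $T$ multiplies its norm by at most $e^{-t^3}$. The bounds $|u|_r\le M_r$ do not depend on $t$ or on the vector.

Let $K=\frac13(t/2T)^{1/d}$, and let $f_1,\dots,f_J$ be an orthonormal basis of $P_KL^2_0$. Then $J\le(3K)^d=t/(2T)$.

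Start with $S_0=e^{t\Delta/2}$. Given $S_{j-1}$, choose such a control for the vector $S_{j-1}f_j$. Let $R_j$ be its solution operator, and put $S_j=R_jS_{j-1}$. All these operators are contractions, so later steps preserve what earlier steps achieved:
$$\|S_Jf_j\|\le e^{-t^3}\quad(1\le j\le J),\qquad\|S_J(1-P_K)\|\le e^{-K^2t/2}.$$
The total duration is at most $t$, and
$$\|S_J\|_{L^2_0\to L^2_0}\le\sqrt J\,e^{-t^3}+e^{-K^2t/2}\le\exp\Big(-\frac{c\,t^{1+2/d}}{(\log t)^{5/d}}\Big).$$

This control does not depend on any initial datum. Use it with $t=2^j$ on the window $[2^j,2^{j+1}]$, for all large $j$, and take $u=0$ before. The resulting flow is uniformly smooth. By any large time $t$, a window of length at least $t/4$ has been completed. Since $5/d<3$, the theorem follows. ∎
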